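\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Nev}{\mathcal{N}}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{example}[lemma]{Example}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Unitary equivalence modulo finite rank]
{On unitary equivalence of self-adjoint operators modulo finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47A55. Secondary 47B15, 47B10, 30E20.}
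\keywords{finite rank perturbation, Aleksandrov--Clark measures,
Weyl--von Neumann theorem}

\begin{abstract}
We classify bounded self-adjoint operators up to unitary equivalence
modulo operators of finite rank, and we determine the least possible
rank to within an absolute factor. This settles the finite rank form of
a problem studied by Poltoratski for rank one. We also compute the
distance between two unitary orbits in the Schatten class $S_p$ for
$0<p\le1$, which extends the theorem of Carey and Pincus below the trace
class. The proofs rest on local changes of Aleksandrov--Clark measures.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ and $B$ be bounded self-adjoint operators on a separable,
infinite-dimensional complex Hilbert space, and let $\mathcal J$ be an
ideal of compact operators. We call $A$ and $B$ \emph{equivalent modulo
$\mathcal J$} if $UAU^*-B\in\mathcal J$ for some unitary $U$.

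For the ideal of all compact operators, the theorem of Weyl and von
Neumann \cite{vN} says that the essential spectrum $\ess(A)$ is a
complete invariant. For the trace class, the Kato--Rosenblum theorem
(see \cite{Ya}) provides a second invariant, the unitary equivalence
class of the absolutely continuous part $A_\ac$. In 1976 Carey and
Pincus \cite{CP} proved that these two invariants, together with a
summability condition on the isolated eigenvalues, decide equivalence
modulo the trace class.

Much less is known about smaller perturbations. Poltoratski \cite{Po}
took up the following question:
\begin{itemize}
\item[(A)] \emph{When is one cyclic operator unitarily equivalent to a
rank one perturbation of another?}
\end{itemize}
He found sufficient conditions for purely singular operators. They
apply, for instance, to two singular cyclic unitary operators whose
spectral measures are mutually singular and have full support. The
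relation in (A) is not transitive, and the equivalence relation
generated by rank one perturbations leads to a classification problem:
\begin{itemize}
\item[(B)] \emph{When are two self-adjoint operators equivalent modulo
the operators of finite rank? When are they equivalent modulo the
Schatten class $S_p$ with $p<1$?}
\end{itemize}
For matrices the least rank is governed by the interlacing inequalities
\cite{Th}. In infinite dimensions we know of no earlier answer to either
part of (B). Here we answer both parts, with no assumption on spectral
type or multiplicity.

Some notation is needed. For an interval $I$, let $N_A(I)$ be the rank
of the spectral projection of $A$ on $I$. Fix a finite singular measure
$\tau$ with respect to which the singular parts of the spectral measures
of $A$ and $B$ are absolutely continuous. Let $m_A$ and $m_B$ be the
multiplicity functions of these singular parts, defined $\tau$-a.e.
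With the convention $\infty-\infty=0$, let $d(A,B)$ be the least
$d\in\{0,1,\dots,\infty\}$ such that
\begin{equation}\label{eq:d}
\begin{aligned}
 |N_A(I)-N_B(I)|&\le d &&\text{for all open intervals } I,\\
 |m_A-m_B|&\le d &&\tau\text{-a.e.}
\end{aligned}
\end{equation}
If $d(A,B)<\infty$, then $\ess(A)=\ess(B)$.

Suppose that $\ess(A)=\ess(B)=K$. The components of $\R\setminus K$
will be called \emph{gaps}. A \emph{shift function} is a function
$\xi\colon\R\setminus K\to\mathbb Z$ that vanishes near $\pm\infty$ and
satisfies
\[
 \xi(y)-\xi(x)=N_A((x,y])-N_B((x,y])
 \quad\text{whenever } [x,y]\subset\R\setminus K.
\]
It is determined by the isolated eigenvalues, up to an integer constant
on each bounded gap. Finally, we write $|E|$ for Lebesgue measure and put
\[
 \rho_0(A,B)=\inf_U\rank(UAU^*-B),\qquad
 \rho_p(A,B)=\inf_U\|UAU^*-B\|_{S_p}^p
\]
for $0<p\le1$, where $U$ runs through the unitary operators.

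\begin{mainthm}
Let $A$ and $B$ be as above.
\begin{enumerate}
\item They are equivalent modulo finite rank if and only if
$A_\ac\cong B_\ac$ and $d(A,B)<\infty$. In that case
\[
 d(A,B)\le\rho_0(A,B)\le 90\,d(A,B).
\]
\item Let $0<p\le1$. If $\ess(A)=\ess(B)$ and $A_\ac\cong B_\ac$, then
\begin{equation}\label{eq:main}
 \rho_p(A,B)=\inf_\xi\sum_{n=1}^\infty
 \bigl(|\{\xi\ge n\}|^p+|\{\xi\le-n\}|^p\bigr),
\end{equation}
where $\xi$ runs through the shift functions. Otherwise
$\rho_p(A,B)=\infty$.
\end{enumerate}
\end{mainthm}

Thus the type of the singular spectrum imposes no restriction, and
neither does the geometry of the essential spectrum. For example, two
singular cyclic operators with the same perfect spectrum are always
unitarily equivalent up to rank $90$. For $p=1$, the criterion for
finiteness of $\rho_p$ in part (2) is a form of the Carey--Pincus
theorem. We do not decide when the least rank is exactly one, so (A)
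itself remains open in general.

Our starting point is an idea of Gallardo-Guti\'errez, Gonz\'alez,
Nieminen and Saksman \cite{GGNS}, who used it to join a non-compact
composition operator to the compact ones. They define an analytic
self-map by prescribing one of its Aleksandrov--Clark measures, and then
remove the singular part of that measure locally rather than all at
once. Each step is small on a short arc because little mass is involved,
and small off the arc by an estimate of the Herglotz kernel. We remove
singular spectrum from an operator in the same manner. The device of
changing a Kre\u{\i}n spectral shift function on short intervals is also
found in Poltoratski's work \cite{Po}. The additional ingredient here is
to change four functions together, in such a way that infinitely many
nested changes never increase the rank.

Section~\ref{sec:AC} recalls the facts that we need about
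Aleksandrov--Clark measures. Section~\ref{sec:Local} shows how local
changes can be combined and applies this to diagonal operators. The Main
Theorem is proved in Section~\ref{sec:Main}, and
Section~\ref{sec:Further} contains an example, an extension to unitary
operators and an open problem.

\section{Aleksandrov--Clark measures}\label{sec:AC}

Apart from Lemma~\ref{le:chain}, the material of this section is
standard; see \cite{Si,Ya}.

\subsection{Definition}

Let $\Nev$ be the class of functions
\begin{equation}\label{eq:G}
 G(z)=s+\int\frac{d\mu(t)}{t-z},
\end{equation}
where $s=\pm1$ and $\mu$ is a finite positive measure with compact
support in $\R$, possibly zero. We call $\mu$ the measure of $G$. The
function $-1/G$ also belongs to $\Nev$:
\[
 -\frac1{G(z)}=-s+\int\frac{d\mu^*(t)}{t-z},\qquad \mu^*(\R)=\mu(\R).
\]
In the normalization of the upper half-plane, $\mu$ and $\mu^*$ are the
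Aleksandrov--Clark measures of $(G-i)/(G+i)$ at the points $1$ and $-1$.

When $s=1$, we have the exponential representation
$G(z)=\exp\int\eta(t)(t-z)^{-1}dt$, where $\eta(t)=\pi^{-1}\arg G(t+i0)$
and $\int\eta\,dt=\mu(\R)$. In particular,
\begin{equation}\label{eq:neg}
 |\{x\in\R\setminus\supp\mu: G(x)<0\}|\le\mu(\R).
\end{equation}

\subsection{Relation to perturbations}\label{sec:pert}

From now on, operators may act on different separable spaces, of any
dimension. We write $A\approx_{k,t}B$ if, for some unitary $U$, the
operator $UAU^*-B$ has rank at most $k$ and trace norm at most $t$. This
relation is symmetric, and its parameters add under concatenation and
under direct sums. It implies $\rho_0(A,B)\le k$ and
$\rho_p(A,B)\le kt^p$.

The rank is subadditive, and so is $\|\cdot\|_{S_p}^p$ for $0<p\le1$
\cite{Mc}. Hence, for $0\le p\le1$, the quantity $\rho_p$ satisfies the
triangle inequality and is countably subadditive under direct sums.

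Let $M_\mu$ denote multiplication by the variable on $L^2(\mu)$. We
write $D(a_n)$ for the diagonal operator with entries $a_n$, and $D_Y$
for the diagonal operator whose eigenvalues are the points of a bounded
countable set $Y$, each taken once.

For $G$ as in \eqref{eq:G}, the operator
$M_\mu+s\langle\,\cdot\,,1\rangle1$ has the cyclic vector $1$ with
spectral measure $\mu^*$. Therefore
\begin{equation}\label{eq:rank1}
 M_\mu\approx_{1,\mu(\R)}M_{\mu^*}.
\end{equation}
If $x\in\R$ satisfies $\int(t-x)^{-2}d\mu<\infty$ and
$s+\int(t-x)^{-1}d\mu=0$, then $(t-x)^{-1}$ is an eigenvector of the
perturbed operator with eigenvalue $x$. We also need the theorem of
Simon and Wolff \cite{SW}:
\begin{itemize}
\item \emph{If $\int(t-x)^{-2}d\mu(t)<\infty$ for Lebesgue-a.e.\ $x$,
then $M_\mu+c\langle\,\cdot\,,1\rangle1$ has pure point spectrum for
Lebesgue-a.e.\ $c$.}
\end{itemize}

\subsection{Functions attached to compact sets}

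For a compact set $E\subset\R$, put
\[
 G_E(z)=\exp\int_E\frac{dt}{t-z}.
\]
This function belongs to $\Nev$ with $s=1$. Its two measures $\kappa_E$
and $\kappa_E^*$ have mass $|E|$ and are supported in $\partial E$. On
the real line, $G_E$ is positive outside $E$ and negative in the
interior of $E$, and
\begin{equation}\label{eq:far}
 |\log G_E(x)|\le\frac{|E|}{\dist(x,E)},\qquad x\in\R\setminus E.
\end{equation}

If $E$ is a finite union of disjoint intervals $[a_n,b_n]$, then
$G_E(z)=\prod(z-b_n)/(z-a_n)$. In that case
$M_{\kappa_E}\cong D(a_n)$ and $M_{\kappa_E^*}\cong D(b_n)$. We will
need one infinite version of this fact.

\begin{lemma}\label{le:chain}
Let $p_1,p_2,\dots$ lie on one side of a point $e$, with
$0<|p_{j+1}-e|\le\frac12|p_j-e|$. Let $E$ consist of $e$ and the closed
intervals between $p_j$ and $p_{j+1}$, where $j$ runs through either the
odd or the even positive integers. Then $\kappa_E$ and $\kappa_E^*$ are
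purely atomic. Their atoms are, respectively, the left and the right
endpoints of these intervals.
\end{lemma}

\begin{proof}
The function $G_E$ has a simple pole at each left endpoint and a simple
zero at each right endpoint. The only other point of $\partial E$ is
$e$, so it suffices to show that $y|G_E(e+iy)|^{\pm1}\to0$ as
$y\downarrow0$. Put
\[
 q_j(y)=\frac{|p_j-e-iy|}{|p_{j+1}-e-iy|}\ge1,
\]
and let $Q_1$ and $Q_2$ be the products of the $q_j$ over odd and even
$j$. Since $q_j(0+)\ge2$, both products tend to infinity as
$y\downarrow0$. Since $yQ_1Q_2=|p_1-e-iy|$, both $yQ_1$ and $yQ_2$ tend
to zero. Finally, $|G_E(e+iy)|$ is one of $Q_1^{\pm1}$, $Q_2^{\pm1}$.
\end{proof}

\section{Local changes of the measures}\label{sec:Local}

The next proposition merges infinitely many local perturbations into a
single one of rank one. The sets involved may be nested, provided that
each stays away from the boundaries of the earlier ones.

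\begin{proposition}\label{prop:glue}
Let $E_1,E_2,\dots$ be a finite or infinite sequence of non-empty
compact subsets of a bounded interval, and let
$s_0,s_1,\dots\in\{1,-1\}$. Put
\[
 G_0=s_0,\qquad G_n=G_{n-1}G_{E_n}^{s_n},\qquad
 S_n=\partial E_1\cup\dots\cup\partial E_n.
\]
Assume that
\begin{enumerate}
\item[(i)] for $n\ge2$, the distance $\delta_n=\dist(E_n,S_{n-1})$ is
positive and $|E_n|\le2^{-n}\delta_n$;
\item[(ii)] for $n\ge1$, the function $G_{n-1}$ has the constant sign
$s_n$ on $E_n$.
\end{enumerate}
Let $(\lambda_n,\lambda_n^*)$ be $(\kappa_{E_n},\kappa_{E_n}^*)$ if
$s_n=1$, and $(\kappa_{E_n}^*,\kappa_{E_n})$ if $s_n=-1$. Then
\[
 \bigoplus_nM_{\lambda_n}\approx_{1,t}\bigoplus_nM_{\lambda_n^*},
 \qquad t=\sum_n|E_n|<\infty.
\]
\end{proposition}

\begin{proof}
The $\delta_n$ are bounded, so $t<\infty$. Write
$\widehat\mu(z)=\int(u-z)^{-1}d\mu(u)$. For measures with disjoint
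compact supports, partial fractions give
\begin{equation}\label{eq:product}
 \widehat\mu\,\widehat\lambda
 =\bigl(\widehat\lambda\,\mu+\widehat\mu\,\lambda\bigr)^{\wedge}.
\end{equation}
The function $H_n=G_{E_n}^{s_n}$ is positive on $\R\setminus E_n$ and
satisfies
\[
 H_n=1+s_n\widehat{\lambda_n},\qquad 1/H_n=1-s_n\widehat{\lambda_n^*}.
\]
By induction, \eqref{eq:product} and (ii) show that $G_n\in\Nev$, and
that its two measures are supported in $S_n$ and are given by
\begin{equation}\label{eq:rec}
 \mu_n=H_n\mu_{n-1}+|G_{n-1}|\lambda_n,\qquad
 \mu_n^*=H_n^{-1}\mu_{n-1}^*+|G_{n-1}|^{-1}\lambda_n^*.
\end{equation}
Expanding at infinity, we get
$\mu_n(\R)=\mu_{n-1}(\R)+s_0s_n|E_n|$. Hence $\mu_n(\R)\le t$.

Iteration of \eqref{eq:rec} yields
\[
 \mu_N=\sum_{n\le N}\Bigl(|G_{n-1}|\prod_{n<k\le N}H_k\Bigr)\lambda_n.
\]
By (i) and \eqref{eq:far}, we have $|\log H_k|\le2^{-k}$ on
$\partial E_n$ for $k>n$. Thus the products converge on $\partial E_n$
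and stay between $1/2$ and $2$. It follows that
$\sum_n\int|G_{n-1}|\,d\lambda_n\le2t$. By dominated convergence,
$\mu_N$ converges in total variation to a measure
$\mu=\sum w_n\lambda_n$, where $w_n>0$ on $\partial E_n$. In the same
way, $\mu_N^*$ converges to a measure $\nu=\sum w_n^*\lambda_n^*$ with
$w_n^*>0$ on $\partial E_n$.

Passing to the limit in
$(s_0+\widehat{\mu_N})(-s_0+\widehat{\mu_N^*})=-1$, we find that
$\nu=\mu^*$. The sets $\partial E_n$ are disjoint, so
$M_\mu\cong\bigoplus M_{\lambda_n}$ and
$M_{\mu^*}\cong\bigoplus M_{\lambda_n^*}$. Now apply \eqref{eq:rank1}.
\end{proof}

Our first application moves eigenvalues within the gaps of a compact
set.

\begin{lemma}\label{le:move}
Let $K\subset\R$ be compact, and let $I_n=[a_n,b_n]$ be non-degenerate
intervals contained in a bounded set. Assume that each $I_n\cap K$ is
empty or consists of one endpoint of $I_n$, and that the sets
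$I_n\setminus K$ are pairwise disjoint and form a locally finite family
in $\R\setminus K$. Put $t=\sum|I_n|$. Then
\[
 D(a_n)\approx_{4,t}D(b_n),\qquad
 \rho_p(D(a_n),D(b_n))\le t^p\quad(0<p\le1).
\]
\end{lemma}

\begin{proof}
Suppose first that no $I_n$ meets $K$. We claim that rank two is then
enough. This is clear for a finite family, so let the family be
infinite. By local finiteness, the distance $\gamma_N$ from the
endpoints of $I_1,\dots,I_N$ to $\bigcup_{n>N}I_n$ is positive. Choose
$0=N_0<N_1<\cdots$ so that
\[
 \sum_{n>N_{i+1}}|I_n|\le2^{-i-2}\gamma_{N_i},\qquad i\ge1,
\]
and let $F_i$ be the union of the $I_n$ with $N_{i-1}<n\le N_i$. The
$F_i$ are disjoint, and each of the sequences $F_1,F_3,\dots$ and
$F_2,F_4,\dots$ satisfies the hypotheses of
Proposition~\ref{prop:glue} with all signs equal to $1$. This proves the
claim.

In general, consider the indices with $a_n\in K$. These points $a_n$ are
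distinct, and none of them lies in another of the corresponding
intervals. We can therefore choose $a_n'\in(a_n,b_n)$ successively, so
close to $a_n$ that the disjoint intervals $[a_n,a_n']$ satisfy (i). By
Proposition~\ref{prop:glue}, one perturbation of rank one replaces all
these $a_n$ by $a_n'$. A second one deals in the same way with the
endpoints $b_n\in K$. The shortened intervals miss $K$, so the claim
applies to them. The total rank is at most $4$, and the trace norms add
up to at most $t$.

For the last assertion, apply \eqref{eq:rank1} to $G_E$ with
$E=I_1\cup\dots\cup I_N$. If two of these intervals share an endpoint,
that point occurs once in each diagonal operator and can be left in
place. Treating the remaining intervals as above, we obtain
$\rho_p\le t^p+4(\sum_{n>N}|I_n|)^p$. Now let $N\to\infty$.
\end{proof}

The second application makes eigenvalues disappear. It is the central
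step of the paper.

\begin{lemma}\label{le:absorb}
Let $\Pi\subset\R$ be bounded and countable. Let $Y$ be a countable set
of accumulation points of $\Pi$ with $Y\cap\Pi=\emptyset$. Then
$D_\Pi\oplus D_Y\approx_{4,\eps}D_\Pi$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Write $Y=\{e_1,e_2,\dots\}$. We construct four sequences of the kind
described in Proposition~\ref{prop:glue}, whose initial functions are
the constants $1,1,-1,-1$. To \emph{insert} a set $E$ into a function
$G$ that has constant sign $s$ on $E$ means to replace $G$ by $GG_E^s$.
This reverses the sign in the interior of $E$ and preserves it outside
$E$.

At step $n$ we will insert one set into each of three of the four
functions. Let $S$ be the union of the boundaries of all the sets
inserted before step $n$. We maintain two properties:
\begin{enumerate}
\item[(a)] $S$ is a compact subset of $\Pi\cup\{e_1,\dots,e_{n-1}\}$;
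\item[(b)] at every point of $\R\setminus S$, exactly two of the four
functions are positive.
\end{enumerate}

By (a), $e_n\notin S$. Choose a closed interval $J$ centred at $e_n$
such that $|J|\le2^{-n}\min\{\eps,\dist(J,S)\}$. Two of the functions
are positive throughout $J$, and the other two are negative. Choose
points $p_1,p_2,\ldots\in\Pi\cap J$ on one side of $e_n$ with
$|p_{j+1}-e_n|\le\frac12|p_j-e_n|$. Let $E$ be the closed interval
between $e_n$ and $p_1$, and let $E'$ and $E''$ be the two sets of
Lemma~\ref{le:chain} formed from these points.

If the $p_j$ lie to the right of $e_n$, insert $E$ into one of the
positive functions, and insert $E'$ and $E''$ into the two negative
ones, one into each. If they lie to the left, interchange the words
``positive'' and ``negative''. Every point of $E$ other than $e_n$ and
the $p_j$ is interior to $E$ and to exactly one of $E'$ and $E''$. At
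such a point one positive and one negative function change sign. Hence
(b) persists, and clearly so does (a).

In both cases, the measures $\lambda$ and $\lambda^*$ of
Proposition~\ref{prop:glue} associated with the three insertions are
purely atomic, with the following atoms:
\[
\begin{array}{c|c|c}
 &\lambda&\lambda^*\\ \hline
 E&e_n&p_1\\
 E'&p_1,p_3,\dots&p_2,p_4,\dots\\
 E''&p_2,p_4,\dots&p_3,p_5,\dots
\end{array}
\]
The first column lists $e_n$ and every $p_j$ once. The second lists
every $p_j$ once.

Since $J\cap S=\emptyset$, different steps use different points of
$\Pi$. Let $\Pi_0$ be the set of all points used. Each of the four
sequences satisfies (i) and (ii), and the sets inserted at step $n$ have
total measure at most $2^{-n}\eps$. Applying
Proposition~\ref{prop:glue} four times and taking the direct sum, we get
$D_{\Pi_0}\oplus D_Y\approx_{4,\eps}D_{\Pi_0}$. It remains to add
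$D_{\Pi\setminus\Pi_0}$ to both sides.
\end{proof}

\section{Proof of Main Theorem: removing the singular spectrum}
\label{sec:Main}

An operator is called \emph{singular} if its absolutely continuous part
is trivial. Most of the work goes into the following statement.

\begin{theorem}\label{thm:wipe}
Let $C$ and $X$ be bounded self-adjoint operators such that $X$ is
singular and $\sigma(X)\subset\ess(C)$. Then $\rho_p(C\oplus X,C)=0$ for
$0<p\le1$. If $X$ has multiplicity at most $m$, then
$\rho_0(C\oplus X,C)\le13m+2$.
\end{theorem}

Two lemmas reduce this to Lemma~\ref{le:absorb}. The first one makes $X$
diagonal. It begins with a well-known use of the Simon--Wolff theorem.

\begin{lemma}\label{le:diag}
Let $X$ be singular and cyclic, with spectrum in a compact set $K$, and
let $\eps>0$. There are countable sets $Y,Y'\subset K$ such that
$X\approx_{5,\eps}D_Y\oplus D_{Y'}$.
\end{lemma}

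\begin{proof}
A scalar spectral measure of $X$ can be written as $\sum\nu_j$, where
the $\nu_j$ are supported in compact sets of Lebesgue measure zero. Each
function $g_j(x)=\int(t-x)^{-2}d\nu_j(t)$ is finite a.e. Choose
$0<c_j\le1$ with
\[
 |\{x\in[-j,j]:c_jg_j(x)>2^{-j}\}|\le2^{-j},
\]
and put $\mu=\sum c_j\nu_j$. Then $X\cong M_\mu$. By the Borel--Cantelli
lemma, $\int(t-x)^{-2}d\mu(t)<\infty$ a.e.

By the Simon--Wolff theorem, after multiplying $\mu$ by a suitable small
positive constant we may assume that $\mu(\R)\le\eps/2$ and that the
measure $\mu^*$ of $-1/G$ is purely atomic, where $G=1+\widehat\mu$. Let
$Y$ be the set of atoms of $\mu^*$ in $K$.

The other atoms $b_n$ are zeros of $G$ in the gaps of $K$. The function
$G$ increases on each gap and is positive to the left of $K$. So each
gap contains at most one $b_n$, such a gap has a left endpoint
$a_n\in K$, and $G<0$ on $(a_n,b_n)$. By \eqref{eq:neg},
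$\sum(b_n-a_n)\le\eps/2$. The conclusion, with $Y'=\{a_n\}$, follows
from \eqref{eq:rank1} and Lemma~\ref{le:move}.
\end{proof}

The second lemma supplies the set $\Pi$. Note that $C$ may be purely
absolutely continuous.

\begin{lemma}\label{le:create}
Let $C$ be bounded and self-adjoint, let $Z\subset\R$ be countable, and
let $\eps>0$. Then $C\approx_{1,\eps}C'\oplus D_\Pi$ for some
self-adjoint $C'$ and some countable set $\Pi\subset\R\setminus Z$ that
accumulates at every non-isolated point of $\sigma(C)$.
\end{lemma}

\begin{proof}
We may assume that $\sigma(C)$ is infinite and that $Z$ is non-empty.
Let $\omega$ be a scalar spectral measure of $C$, and let $\Delta$ be a
countable dense subset of $\sigma(C)$. Let $U_1,U_2,\dots$ list the open
intervals with rational endpoints that contain a non-isolated point of
$\sigma(C)$. Let $z_1,z_2,\dots$ list $Z$, with every point repeated
infinitely often.

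We construct positive measures $\mu_k\ll\omega$ whose supports are
single points or compact sets disjoint from $\Delta$, and we put
$G_k=-1+\sum_{j\le k}\widehat{\mu_j}$. After step $k$ we will also have
disjoint closed intervals $V_j\subset U_j$, $j\le k$, which miss the
supports of $\mu_1,\dots,\mu_k$ and on each of which $G_k$ passes from a
negative to a positive value. Later steps only shrink these intervals.

Consider step $k$. The increasing function $G_{k-1}$ has exactly one
zero in each $V_j$, $j<k$. The set $\Delta\cap U_k$ is infinite, so it
contains a point $y$ that is none of these zeros and lies in none of the
earlier supports. Shrink each $V_j$ around its zero so that
$y\notin V_j$ and $|V_j|\le2^{-k}$. Choose $J=[y-r,y+r]\subset U_k$,
disjoint from the $V_j$ and from the earlier supports, with
$G_{k-1}(y\pm r)\ne0$. By monotonicity,
\begin{equation}\label{eq:alt}
 G_{k-1}(y+r)>0\quad\text{or}\quad G_{k-1}(y-r)<0.
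\end{equation}

We will take $\mu_k=c\nu$, where $\nu$ is a probability measure on
$[y-r/2,y+r/2]$. First fix $0<c\le2^{-k}\eps$ so small that, for every
such $\nu$, the functions $G_k$ and $G_{k-1}$ have the same signs at
$y\pm r$ and at the endpoints of the $V_j$, and
\begin{equation}\label{eq:der}
 \int\frac{d\mu_k(t)}{(t-x)^2}\le2^{-k},\qquad x\in V_j,\ j<k.
\end{equation}
Next choose $0<h<r/2$ with $c/(3h)>\max_J|G_{k-1}|$. The interval
$(y-h,y+h)$ has positive $\omega$-measure. If it contains an atom of
$\omega$, let $\nu$ be the unit mass there. Otherwise let $\nu$ be the
normalized restriction of $\omega$ to a compact subset of
$(y-h,y+h)\setminus\Delta$ of positive measure. Then
$G_k(y+2h)<0<G_k(y-2h)$. By \eqref{eq:alt}, one of the intervals
$[y+2h,y+r]$ and $[y-r,y-2h]$ can serve as $V_k$.

Finally, suppose that $z_k\in V_j$ for some $j<k$. Since
$\widehat\nu(z_k)\ne0$, a slight decrease of $c$ ensures that
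$G_k(z_k)\ne0$ and preserves all the strict inequalities above. We then
shrink $V_j$ around the zero of $G_k$ so as to exclude $z_k$. This ends
step $k$.

The successive intervals $V_j$ shrink to a point $x_j\in U_j$. The
points $x_j$ are distinct and lie outside $Z$. Put $\mu=\sum\mu_k$. By
\eqref{eq:der}, $\int(t-x_j)^{-2}d\mu<\infty$, and $G_k'$ is bounded on
the $k$th version of $V_j$ by a constant independent of $k$. That
interval contains $x_j$ and a zero of $G_k$, and its length tends to
zero. Hence $G_k(x_j)\to0$, that is, $\int(t-x_j)^{-1}d\mu=1$.

By Section~\ref{sec:pert}, every $x_j$ is an eigenvalue of
$M_\mu-\langle\,\cdot\,,1\rangle1$. Since $\mu\ll\omega$, the operator
$M_\mu$ is a direct summand of $C$, and $\mu(\R)\le\eps$. So
$\Pi=\{x_j\}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wipe}]
Fix $\eps>0$. Write $X$ as a direct sum of cyclic operators, with at
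most $m$ summands if the multiplicity is at most $m$. Apply
Lemma~\ref{le:diag} to the $n$th summand, with $K=\ess(C)$ and error
$2^{-n}\eps$. This replaces $X$ by $\bigoplus_lD_{Y_l}$, where the sets
$Y_l\subset\ess(C)$ are countable and there are two for each summand.

A point of $\ess(C)$ that is isolated in $\sigma(C)$ is an eigenvalue of
infinite multiplicity. Adding countably many copies of it does not
change the unitary equivalence class of $C$. We may therefore assume
that the $Y_l$ consist of non-isolated points of $\sigma(C)$.

Apply Lemma~\ref{le:create} with $Z=\bigcup Y_l$. Each interval $U_k$ in
its proof contains infinitely many points of $\Pi$. By enumerating the
pairs $(k,l)$ and choosing a new point of $\Pi\cap U_k$ for each, we
obtain disjoint sets $\Pi_l\subset\Pi$, each accumulating at all
non-isolated points of $\sigma(C)$. Lemma~\ref{le:absorb} gives
\[
 D_{\Pi_l}\oplus D_{Y_l}\approx_{4,\,2^{-l}\eps}D_{\Pi_l}.
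\]
We have now passed from $C\oplus X$ to $C'\oplus D_\Pi$, and one more
perturbation of rank one returns us to $C$.

The total rank is at most $5m+1+8m+1$. For $0<p\le1$, the same chain of
perturbations gives
\[
 \rho_p(C\oplus X,C)\le2\eps^p+9\sum_{n\ge1}(2^{-n}\eps)^p,
\]
which tends to zero with $\eps$.
\end{proof}

\subsection*{The upper estimates}

Assume that $\ess(A)=\ess(B)=K$ and $A_\ac\cong B_\ac$. Decompose
\[
 A=A_\ac\oplus A_K\oplus A_0,\qquad B=B_\ac\oplus B_K\oplus B_0,
\]
where $A_K$ and $B_K$ are the singular parts carried by $K$, and the
diagonal operators $A_0$ and $B_0$ contain the eigenvalues outside $K$.

Let $\xi$ be a shift function. On each gap it is a right-continuous step
function with locally finitely many jumps, and it vanishes outside the
convex hull of $\sigma(A)\cup\sigma(B)$. For $n\ge1$, let
$\mathcal I_n^+$ consist of the closures of those components of
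$\{\xi\ge n\}$ that are not entire gaps. Define $\mathcal I_n^-$ in the
same way from $\{\xi\le-n\}$. Each of these families satisfies the
hypotheses of Lemma~\ref{le:move}.

Orient the intervals of $\mathcal I_n^+$ from left to right, and those
of $\mathcal I_n^-$ from right to left. At a point $x\notin K$, the jump
of $\xi$ is
\[
 h=\dim\ker(A-x)-\dim\ker(B-x).
\]
Counting the levels crossed by this jump, we see that $x$ is the initial
point of exactly $\max(h,0)$ intervals and the terminal point of exactly
$\max(-h,0)$ intervals, over all the families together.

Let $X_0$ be the diagonal operator listing the initial points that lie
in $K$, and let $Y_0$ list the terminal points in $K$. After a common
summand is removed, $A_0\oplus X_0$ lists all the initial points and
$B_0\oplus Y_0$ lists all the terminal points. Lemma~\ref{le:move},
applied to each family, now gives
\begin{equation}\label{eq:layers}
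 \rho_p(A_0\oplus X_0,B_0\oplus Y_0)\le
 \sum_{n\ge1}\bigl(|\{\xi\ge n\}|^p+|\{\xi\le-n\}|^p\bigr)
\end{equation}
for $0<p\le1$.

Choose singular operators $X_1$ and $Y_1$, with spectra in $K$, such
that $A_K\oplus X_1\cong B_K\oplus Y_1$. Put $X=X_0\oplus X_1$ and
$Y=Y_0\oplus Y_1$. For $0\le p\le1$ we have
\begin{equation}\label{eq:triangle}
 \rho_p(A,B)\le\rho_p(A,A\oplus X)
 +\rho_p(A_0\oplus X_0,B_0\oplus Y_0)+\rho_p(B\oplus Y,B).
\end{equation}

For $p>0$, take $X_1=B_K$ and $Y_1=A_K$. The first and last terms in
\eqref{eq:triangle} vanish by Theorem~\ref{thm:wipe}. Thus
\eqref{eq:layers} proves the inequality $\le$ in \eqref{eq:main}.

For $p=0$, suppose that $d=d(A,B)<\infty$. If $d=0$, then $A\cong B$, so
let $d\ge1$. Choose $\xi$ so that it vanishes somewhere in each gap. For
$[x,y]$ contained in a gap, the interval $(x,y]$ contains the same
eigenvalues as a slightly longer open interval. Hence \eqref{eq:d} gives
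$|\xi|\le d$, and at most $2d$ of the families are non-empty. By
Lemma~\ref{le:move}, the middle term in \eqref{eq:triangle} is at most
$8d$.

Within one family the initial points are distinct, and so are the
terminal points. Thus $X_0$ and $Y_0$ have multiplicity at most $2d$.
Take $X_1$ and $Y_1$ with the multiplicity functions $(m_B-m_A)_+$ and
$(m_A-m_B)_+$ on $K$. Then $X$ and $Y$ have multiplicity at most $3d$,
and Theorem~\ref{thm:wipe} yields
\[
 \rho_0(A,B)\le2(39d+2)+8d\le90d.
\]

\subsection*{The lower estimates}

These follow from classical arguments. After conjugating $A$, suppose
that $V=B-A$ is of trace class. The theorems of Weyl and of Kato and
Rosenblum give $\ess(A)=\ess(B)$ and $A_\ac\cong B_\ac$.

Suppose that $\rank V=k<\infty$, and let $I=(c-r,c+r)$. Every non-zero
vector $f\in\ker V$ in the spectral subspace of $A$ for $I$ satisfies
$\|(B-c)f\|<r\|f\|$. So the spectral projection of $B$ on $I$ is
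injective on the space of these vectors, and $N_A(I)\le N_B(I)+k$. The
reverse inequality follows by symmetry. As the operators are bounded, it
is enough to consider bounded intervals.

Next, the range of $V$ generates the same reducing subspace for $A$ and
for $B$. On this subspace both operators have multiplicity at most $k$,
and on its orthogonal complement they coincide. Hence $|m_A-m_B|\le k$,
and so $d(A,B)\le k$. This proves part (1).

Now suppose that $V\in S_p$ with $0<p\le1$, and let $v_j$ be its
non-zero eigenvalues. We use the following facts from Kre\u{\i}n's
theory \cite[Ch.~8]{Ya}. Adding the rank one terms of $V$ one at a time
expresses the spectral shift function of the pair as a sum
$\xi=\sum\xi_j$ in $L^1$, where
\[
 0\le\operatorname{sgn}(v_j)\,\xi_j\le1,\qquad \int|\xi_j|\,dx=|v_j|.
\]
Outside the essential spectrum $K$, the function $\xi$ agrees a.e.\ with
a shift function in our sense.

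Let $u_1\ge u_2\ge\cdots$ be the positive eigenvalues of $V$, followed
by zeros if necessary, and put $t_k=|\{x\notin K:\xi(x)\ge k\}|$. The
terms belonging to $u_1,\dots,u_n$ contribute at most $n$ to $\xi$.
Therefore
\[
 \sum_{k>n}t_k=\int_{\R\setminus K}(\xi-n)_+\,dx\le\sum_{j>n}u_j,
 \qquad n\ge0.
\]
Given $\lambda>0$, let $n$ be the number of indices with $u_j>\lambda$.
Then
\[
 \sum_k\min(t_k,\lambda)\le n\lambda+\sum_{j>n}u_j
 =\sum_j\min(u_j,\lambda).
\]
For $p<1$, integration against $\lambda^{p-2}d\lambda$ over $(0,\infty)$
gives $\sum t_k^p\le\sum u_j^p$. For $p=1$, this is the case $n=0$
above. The same argument applies to $-\xi$ and the negative eigenvalues.
Adding the two estimates proves the inequality $\ge$ in \eqref{eq:main},
and with it the Main Theorem. \qed

\begin{remark}
Let us explain why the construction takes this form. Multiplying an
unwanted part of a spectral measure by a small positive constant does
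not change the operator at all, so nothing is gained by shrinking all
the masses together. As in \cite{GGNS}, we work on one short interval at
a time, and \eqref{eq:far} shows that the rest of the measure is hardly
affected.

The intervals are necessarily nested when the unwanted eigenvalues are
dense in the spectrum. A single function of $\Nev$ allows a move in only
one direction at a given place, and the move reverses its sign there. In
Lemma~\ref{le:absorb}, the move from $e_n$ to $p_1$ is followed by moves
from each $p_j$ to $p_{j+1}$, which cover the same interval in the
opposite direction. The total spectral shift is zero. This is why the
same supply of signs is available at every depth of nesting.
\end{remark}

\section{Further remarks and open problems}\label{sec:Further}

For matrices, the least rank equals $d(A,B)$. One might hope that in
infinite dimensions it exceeds $d(A,B)$ by at most a constant. This is
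not the case.

\begin{example}\label{ex:rank}
Let $B=D(2^{-j})_{j\ge1}$, and let $A$ be the direct sum of $B$ and the
zero operator on $\mathbb C^d$, where $d\ge1$. Then $d(A,B)=d$, while
$\rho_0(A,B)\ge2d+1$.
\end{example}

\begin{proof}
The value of $d(A,B)$ is immediate from \eqref{eq:d}. Let $B'\cong B$ be
such that $V=B'-A$ has finite rank, and let $V_+$ and $V_-$ be the
positive and negative parts of $V$. Since $B'$ is positive and
injective, the form of $V$ is positive definite on $\ker A$. So is the
form of $V_+$, and hence $\rank V_+\ge d$.

For $t>0$ we have $A+V_+=B'+V_-$ and $\det(1+A/t)=\det(1+B'/t)$.
Consequently,
\[
 \det\bigl(1+V_+^{1/2}(A+t)^{-1}V_+^{1/2}\bigr)
 =\det\bigl(1+V_-^{1/2}(B'+t)^{-1}V_-^{1/2}\bigr).
\]
The operator $(A+t)^{-1}$ dominates $t^{-1}$ times the projection onto
$\ker A$, so the left side is at least $ct^{-d}$ for some $c>0$. In
particular, $V_-\ne0$. Since $t(B'+t)^{-1}\to0$ strongly as $t\to0$, the
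right side is $o(t^{-\rank V_-})$. Therefore $\rank V_-\ge d+1$.
\end{proof}

For $d=1$, the three insertions made in one step of
Lemma~\ref{le:absorb} show that the least rank in this example is
exactly $3$.

The classification carries over to the circle, the original setting of
Clark's perturbations. For unitary operators, define $d$ by \eqref{eq:d}
with open arcs in place of intervals.

\begin{proposition}
Two unitary operators $W_1$ and $W_2$ on a separable,
infinite-dimensional Hilbert space are equivalent modulo finite rank if
and only if their absolutely continuous parts are unitarily equivalent
and $d(W_1,W_2)<\infty$.
\end{proposition}

\begin{proof}
Necessity is proved as in Section~\ref{sec:Main}. One writes an arc as
the intersection of the circle with an open disc, and uses the unitary
version of the Kato--Rosenblum theorem \cite{Ya}.

For sufficiency, note that the essential spectra agree. If they are not
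the whole circle, some point of the circle belongs to both resolvent
sets. A Cayley transform with its pole at that point gives bounded
self-adjoint operators that satisfy the conditions of the Main Theorem,
and the inverse transform preserves the rank of a difference.

If the essential spectra are the whole circle, cut the circle at two
points that are not eigenvalues of either operator. The parts of $W_1$
and $W_2$ on either arc have the closure of that arc as both their
spectrum and their essential spectrum. The previous case applies to each
of the two pairs.
\end{proof}

By the Cayley transform, this also decides when two unbounded
self-adjoint operators have unitarily equivalent copies whose resolvents
differ by an operator of finite rank.

Example~\ref{ex:rank} shows that the best constant in part (1) of the
Main Theorem lies between $3$ and $90$. We have not tried to optimize
the upper bound. A finer question remains.

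\begin{problem}
Find the exact value of $\rho_0(A,B)$ in terms of the spectral data of
$A$ and $B$.
\end{problem}

A solution would include an answer to Poltoratski's question (A). The
example indicates that it must take into account how the isolated
eigenvalues approach the singular spectrum inside $K$, which is
information that $d(A,B)$ does not record.

\end{document}
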